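\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\pt}{[\operatorname{pt}]}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\overline{\mathcal A}}
\newcommand{\cN}{\mathcal N}

\title[Lagrangian intersections]{Lagrangian intersections and the flat section of a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether a Fano manifold can contain two disjoint monotone Lagrangian tori, with no hypothesis on their Floer cohomology. More generally, we allow any Lagrangians with integral disc areas and without contractible closed geodesics. We show that a disjoint pair forces the subconnection of the quantum connection generated by the flat section of a point to be isotropic. We then exclude this for all toric Fano manifolds, all flag manifolds, all Fano manifolds of dimension at most three, and every Fano manifold whose rational curves of low degree move in at most one more than the expected dimension. In these manifolds any two such Lagrangians meet, and none of them is displaceable.
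\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed simply connected symplectic manifold of dimension $2n>0$ with $[\omega]=c_1(X)$, for example a Fano manifold with an anticanonical K\"ahler form. A Lagrangian $L\subset X$ is monotone if the area of every disc with boundary on $L$ is half of its Maslov index. A basic question is whether a monotone Lagrangian torus in a Fano manifold can be displaced by a Hamiltonian isotopy, or more generally whether two such tori can be disjoint.

The Clifford torus in $\PP^n$ is not displaceable by \cite{BEP} and \cite{Cho}, and the same holds for the monotone fibre of a toric Fano manifold \cite{EP}. The intersection theorems of \cite{BC} and \cite{EP} apply to other tori once their Floer cohomology is known to be nonzero. Already $\PP^2$ contains infinitely many inequivalent monotone tori \cite{Via}, and there is no classification that would allow one to check this hypothesis. Without it, Hind and Kerman \cite{HK} proved that every Lagrangian torus with integral disc areas in the monotone $S^2\times S^2$ meets the product of the equators.

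In this article both Lagrangians are arbitrary members of the following class.

\begin{definition}
A closed connected Lagrangian $L\subset X$ is \emph{admissible} if $\omega(\pi_2(X,L))\subset\mathbb Z$ and $L$ has a Riemannian metric with no contractible closed geodesic.
\end{definition}

Monotone tori are admissible, because their Maslov indices are even. So are all Lagrangians with integral disc areas that carry a metric of nonpositive curvature.

Our obstruction depends only on the quantum cohomology of $X$. The quantum connection has a flat section $s(z)=\pt+O(z^{-1})$, one of whose components is the quantum period. Let $\cN$ be the smallest subspace of $H^*(X)\otimes\C(z)$ that contains $s$ after extension of scalars. We call $\cN$ \emph{isotropic} if $(v(z),v'(-z))=0$ for all $v,v'\in\cN$, where $(\,,)$ is the Poincar\'e pairing.

\begin{theorem}[=Theorem \ref{thm-isotropic}]\label{intro-isotropic}
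If $X$ contains two disjoint admissible Lagrangians, then $\cN$ is isotropic for every value of the Novikov parameters.
\end{theorem}

For a Fano manifold, let $R_e\subset X\times X$ be the set of pairs of points that lie on a genus zero stable map of anticanonical degree $e$. Its expected dimension is $n+e-1$. We use the weaker condition
\begin{equation}\label{excess}
\dim R_e\leq n+e\qquad\text{for }1\leq e<n.
\end{equation}

\begin{theorem}[=Theorem \ref{thm-main}]\label{intro-main}
Any two admissible Lagrangians in a Fano manifold $X$ intersect in each of the following cases.
\begin{enumerate}
\item $X$ satisfies \eqref{excess}. This includes all flag manifolds $G/P$, all Fano manifolds of dimension at most three, and all Fano fourfolds that have no prime divisor in which any two points are joined by a rational curve of anticanonical degree one.
\item $X$ is toric.
\item $X$ satisfies Conjecture $\mathcal O$ and Gamma conjecture I of \cite{GGI}.
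\end{enumerate}
In particular, no symplectomorphism of $X$ displaces a monotone Lagrangian torus.
\end{theorem}

\begin{remark}
We have not proved the statement for every Fano manifold. Theorem \ref{intro-isotropic} reduces it to the algebraic assertion that $\cN$ is not isotropic. Our proof of that assertion uses \eqref{excess} only in Lemma \ref{lem-enumerative}.
\end{remark}

The starting point for Theorem \ref{intro-isotropic} is an idea of Cieliebak and Mohnke \cite{CM}. A curve that satisfies many local conditions at a point of $L$ breaks into many planes when the neck around $L$ is stretched. Tonkonog \cite{Ton} used this to identify the period of the disc potential with the quantum period. We use it to represent $s$ by a cycle in $S^1$-equivariant Floer theory whose orbits have bounded action. Tracking the action under division by the equivariant parameter is in the spirit of \cite{GH}, and inverting that parameter is the Tate construction of \cite{ACF}. The last step imitates the proof in \cite{EP} that heavy and superheavy sets meet.

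For Theorem \ref{intro-main}(1), we show that isotropy would make the matrix of descendant invariants with two point insertions have finite rank. A B\'ezout inequality on spaces of quasimaps then forces the regularized quantum period to diverge, which is impossible.

\section{Preliminaries on quantum cohomology and Floer theory}

\subsection{The flat section of a point}

Put $\mathsf H=H^*(X,\C)$, and let $\phi_i$ and $\phi^i$ be dual bases. Fix a character $\beta\mapsto Q^\beta$ of $H_2(X,\mathbb Z)$. A sphere of class $\beta$ and degree $d=c_1\cdot\beta$ is counted with weight $Q^\beta q^d$. The variables $q$ and $z$ have degree two. The equation
\begin{equation}\label{flat}
zq\partial_q s=c_1\star s,\qquad s=\pt+O(q)
\end{equation}
has a unique solution in $\mathsf H[z^{\pm1}][[q]]$, because $dz-c_1\cup$ is invertible for $d>0$. Uniqueness also holds modulo any power of $q$. The solution is
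\[
s=\pt+\sum_{\beta\neq0}\sum_iQ^\beta q^{c_1\cdot\beta}
\Big\langle\frac{\pt}{z-\psi},\phi_i\Big\rangle_{0,2,\beta}\phi^i,
\]
see \cite{Giv}. For Fano manifolds the symplectic and algebraic quantum products agree \cite{Sie}.

Since $s$ is homogeneous, nothing is lost by setting $q=1$. We write $s(z)$ for the result. If $\operatorname{gr}$ multiplies a class by half of its degree, then
\begin{equation}\label{flat-z}
z^2\partial_zs=\big(z(n-\operatorname{gr})-c_1\star\big)s.
\end{equation}
Thus $s$ is an entire function of $1/z$ of exponential type. The quantum period is
\[
G(t)=(s(1/t),1)=\sum_{d\geq0}g_dt^d,\qquad |d!\,g_d|\leq C^d.
\]

Put $\mathbb F=\C((z^{-1}))$. The space $\cN$ of the introduction is
\[
\cN=\{\lambda(s):\ \lambda\colon\mathbb F\to\C(z)\text{ is $\C(z)$-linear}\}.
\]
Choose a basis $v_j$ of the $\C[z]$-module $\cN\cap\mathsf H[z]$. This module is a direct summand of $\mathsf H[z]$, so the vectors $v_j(0)$ are independent. We have
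\begin{equation}\label{frame}
s=\sum_jf_jv_j,
\end{equation}
where the $f_j\in\mathbb F$ are independent over $\C(z)$ and converge for $z\neq0$.

\subsection{The equivariant Floer complex}\label{sec-floer}

We recall the Morse model of $S^1$-equivariant Floer theory; see \cite{BO}, \cite{Sei} and \cite{LJ}. We use the standard transversality, compactness, orientation and gluing theory for monotone manifolds \cite{MS}.

The function $\sum_i i|w_i|^2$ on $S^\infty/S^1=\PP^\infty$ has critical points $c_0,c_1,\ldots$. The cell $\PP^j\setminus\PP^{j-1}$ flows up to $c_j$. Given $H\colon X\to\mathbb R$, choose $h_\theta$, for $\theta\in\mathbb R/\mathbb Z$, such that $H+h_\theta$ is nondegenerate and $|h_\theta|\leq1/16$. Set
\[
H_{\theta,w}=H+\sum_i\rho(|w_i|)\,h_{\theta\pm\arg(w_i)/2\pi}.
\]
Here $\rho$ is nondecreasing, vanishes on $[0,3/4]$ and equals $1$ near $1$. The sign records the direction in which $S^1$ rotates the domain. Choose generic almost complex structures that are equivariant and invariant under the shift of the coordinates $w_i$.

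The complex $\mathsf C$ is generated over $\C[z]$ by the capped periodic orbits $(\gamma,D)$ of $H+h_\theta$. Recapping by $\beta$ is identified with multiplication by $Q^\beta q^{c_1\cdot\beta}$. The degree of $(\gamma,D)$ is the index of Floer planes asymptotic to $\gamma$ in the class $D$. Define
\[
\cA(\gamma,D)=-\int_D\omega+\int_\gamma(H+h_\theta)\,d\theta,
\qquad
\bA(\gamma)=\cA(\gamma,D)+\tfrac12\deg(\gamma,D).
\]
The second number does not depend on $D$. The sign of the Hamiltonian vector field is such that $\cA$ decreases from the input of a Floer cylinder to its output.

The differential is $\delta=\sum_jz^j\delta_j$, where $\delta_j$ counts Floer cylinders coupled to gradient lines from $c_0$ to $c_j$. Along a gradient line each $|w_i|$ has at most one local maximum. The error term in the energy identity is therefore zero for $j=0$ and at most $2(j+1)/16\leq j/2$ for $j\geq1$.

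Define the \emph{level} of the monomial $(\gamma,D)z^j$ to be $\cA(\gamma,D)-j/2$. The monomials of level at most $\ell$ span a subcomplex $F_\ell$. For a monomial of degree $2k$ we have
\begin{equation}\label{level}
\text{level}=\bA(\gamma)-k+j/2.
\end{equation}
There are finitely many orbits. Hence a bound on the level bounds $j$ in each degree, and $\delta$ is polynomial in $z$.

Capping off at either end gives the equivariant PSS maps
\[
\Phi\colon\mathsf H[z,q^{\pm1}]\to\mathsf C,\qquad
\Psi\colon\mathsf C\to\mathsf H[z,q^{\pm1}].
\]
They are polynomial by the same estimate, and $\Psi\Phi=\operatorname{id}$. Indeed, after gluing we can deform to the zero Hamiltonian and a fixed generic almost complex structure, and then only constant spheres meet the constraints. At $q=1$, the cohomology of $\mathsf C\otimes\C(z)$ has dimension at most that of $\mathsf C/z\mathsf C$, which is $\dim\mathsf H$. So $\Phi$ and $\Psi$ induce inverse isomorphisms over $\C(z)$.

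Turning the cylinders around, and reversing the order of the $w_i$, identifies the dual complex $\mathsf C^\vee$ with an equivariant complex for $-H$ with the opposite direction of rotation. Its PSS map to $\mathsf H$ is $\Phi^\vee$. Action and degree become $-\cA$ and $2n-\deg$, so $\bA$ becomes $n-\bA$.

\section{Planes with bounded moments}

In this section $L$ is admissible and $x\in L$. Let $U=\{r<1\}\subset T^*L$ be a Weinstein neighbourhood with embedded closure, where $r$ is the norm for a suitably scaled metric without contractible closed geodesics. We assume that $H$ is constant on $U$.

\subsection{The compactness lemma}

Write the Liouville form as $r\alpha$. The form $\alpha$ is bounded on $U\setminus L$. Fix a smooth positive function $\kappa$ on $[0,\infty)$ that is constant near $0$ and satisfies $\kappa(r)=r$ for $r\geq1$. For $0<\epsilon\leq1/2$ put $\kappa_\epsilon(r)=\epsilon\kappa(r/\epsilon)$. Let $J_\epsilon$ be the compatible almost complex structure on $U$ that sends a vertical vector to $\kappa_\epsilon^{-1}$ times the corresponding horizontal vector. Letting $\epsilon\to0$ stretches the neck around $L$.

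The structure $J_\epsilon$ preserves the contact planes of every level of $r$, and it sends $\partial_r$ to a positive multiple of the Reeb field. Consequently $d(\varphi(r)\alpha)$ is nonnegative on complex lines whenever $\varphi\geq0$ and $\varphi'\geq0$.

Let $\zeta$ be a coordinate on $\C$ and $\theta=\arg\zeta/2\pi$. On $|\zeta|\leq3$ we consider maps $u$ satisfying
\begin{equation}\label{floer}
u(0)=x,\qquad (du-\tau X_H\otimes d\theta)^{0,1}=0,\qquad 0\leq\tau\leq1.
\end{equation}
There is no singularity at $0$, because $X_H$ vanishes on $U$. We say that the equation has \emph{depth} $\epsilon$ if the almost complex structure, which may depend on $\zeta$, is as follows.
\begin{itemize}
\item On $U$ it is $J_{\epsilon(|\zeta|)}$, where $\epsilon(|\zeta|)=\epsilon$ for $|\zeta|\leq1$ and $\epsilon(|\zeta|)=1/2$ for $|\zeta|\geq2$.
\item Outside $U$ it belongs to a fixed $C^\infty$-compact set of compatible structures, large enough to allow generic perturbations.
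\end{itemize}

Fix a smooth function $\chi$ on $X$ that vanishes on $\overline U$ and is positive elsewhere. Let $\nu_u$ be the energy measure of $u$ on the unit disc, multiplied by $\chi\circ u$. Its support avoids $0$. The \emph{moments} of $u$ are
\[
p_j(u)=\int\zeta^{-j}\,d\nu_u,\qquad j\geq1.
\]

\begin{lemma}\label{lem-compact}
For every $a\geq1$ there are $\epsilon_a,\rho_a>0$ with the following property. Suppose that $u$ solves \eqref{floer} with depth at most $\epsilon_a$, has energy less than $a$, and satisfies $|p_j(u)|\leq1$ for $1\leq j\leq a$. Then $u$ maps the disc $|\zeta|<\rho_a$ into $U$.
\end{lemma}

\begin{proof}
Otherwise there are such solutions $u_k$, with depths $\epsilon^{(k)}\to0$, for which the distance $\rho^{(k)}$ from $0$ to $u_k^{-1}(X\setminus U)$ tends to zero.

We first bound the Hofer energy. Let $\varphi\colon[0,1]\to[0,1]$ be nondecreasing, a multiple of $r$ near $0$, and equal to $r$ near $1$. Replace $\omega$ by $d(\varphi\alpha)$ on $U$. The resulting energy density is nonnegative. By Stokes' theorem, its integral over $|\zeta|\leq b$ differs from the usual energy by
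\[
\int_{|\zeta|=b}u_k^*\big((\varphi-r)\alpha\big).
\]
The equation on $2\leq|\zeta|\leq3$ does not involve the depth. So for some $b\in[2,3]$ the image of this circle has length bounded independently of $k$. This gives a bound that is uniform in $k$ and $\varphi$.

Now put $v_k(\zeta)=u_k(\rho^{(k)}\zeta)$. The map $v_k$ sends the open unit disc into $U$ and a point of the unit circle into $\partial U$. Its Hamiltonian term is uniformly bounded, since $d\theta$ is invariant under scaling and the term vanishes for $|\zeta|<1$.

Measure derivatives in metrics that equal $\omega(\cdot,J_\epsilon\cdot)/\kappa_\epsilon$ on $U$, with $\epsilon=\epsilon^{(k)}$, and are fixed outside $U$. These have uniformly bounded geometry. Their pointed limits are $T^*L$, the symplectization of $\partial U$, and $X\setminus L$, each with cylindrical ends. At a point where the derivatives of $v_k$ blow up, rescaling gives a nonconstant holomorphic plane of finite Hofer energy in one of these three spaces. By Hofer's theorem \cite{Hof}, such a plane either extends to a sphere, or has a sequence of large circles converging to a closed Reeb orbit.

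In $T^*L$ and in the symplectization, the first alternative contradicts exactness, and the second gives a contractible closed geodesic. So the plane lies in $X\setminus L$, and for the same reasons it is not contained in $\overline U$. Its area is the area of a sphere or of a disc with boundary on $L$, hence a positive integer.

After passing to a subsequence, the derivatives are therefore locally bounded outside a set $S\subset\{|\zeta|\geq1\}$ with fewer than $a$ elements, and a plane as above forms at each point of $S$. The set $\C\setminus S$ is connected and $v_k(0)=x$. Hence each compact subset of $\C\setminus S$ stays at bounded distance from $x$, while the distance from $x$ to $\partial U$ tends to infinity. In particular $S$ is nonempty.

It follows that a subsequence of the rescaled measures $\nu_{u_k}$ converges weakly on $\C$ to $\sum_{\zeta\in S}m_\zeta\delta_\zeta$, with all $m_\zeta>0$. These measures have bounded mass and are supported in $|\zeta|\geq1$, so their moments converge too. The $j$th moment is $(\rho^{(k)})^jp_j(u_k)$, which tends to zero. Thus
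\[
\sum_{\zeta\in S}m_\zeta\zeta^{-j}=0,\qquad 1\leq j\leq a.
\]
This contradicts the nonvanishing of the Vandermonde determinant.
\end{proof}

\subsection{The classes $\xi_a$}

The moment $p_j$ transforms under rotation like the $j$th power of the cotangent line at $0$. We choose the direction of rotation so that this line has equivariant Euler class $z$. Then $p_j$ transforms like $w_0^j$. For the opposite direction, everything below holds with $z$ replaced by $-z$ and $w_0$ by $\bar w_0$.

Consider pairs $(w,u)$ modulo $S^1$. Here $w\in S^\infty$ lies over $\PP^j\setminus\PP^{j-1}$, and $u\colon\C\to X$ is a Floer plane asymptotic to an orbit $\gamma$. On $|\zeta|\leq3$ it solves \eqref{floer} with $\tau=1$ and depth at most $\epsilon_a$. Further out, the data interpolate to those of Section \ref{sec-floer} along the gradient half-line from $w$ to $c_j$. Impose
\begin{equation}\label{constraints}
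p_i(u)=\eta_i(w),\qquad 1\leq i\leq a,
\end{equation}
where $\eta_i$ is a generic equivariant function with $|\eta_i|\leq1$. Away from the cylindrical end, the data need not be invariant under the shift.

A rigid solution contributes the monomial $\pm(\gamma,u)z^j$, which has degree $2n+2a$. The energy identity gives
\[
E(u)\leq H(x)+\tfrac12-\text{level}.
\]
Let $E_a$ be the sum of the contributions of level greater than
\[
\ell_a=H(x)-a+1.
\]
All the planes involved have energy less than $a$. Note that $E_0=0$.

\begin{lemma}\label{lem-classes}
The chain $E_a$ is a cycle in $\mathsf C/F_{\ell_a}$, and its class $\xi_a$ is independent of the choices. The image of $\xi_{a+1}$ in the cohomology of $\mathsf C/F_{\ell_a}$ is $(a+1)z\,\xi_a$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-compact}, all solutions send a fixed disc about $0$ into $U$, where $\omega$ is exact. So there is neither breaking nor bubbling near $0$.

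We obtain transversality by varying the data on $|\zeta|>3$, the almost complex structure outside $U$, and the $\eta_i$. This also suffices for simple sphere bubbles, since they all leave $\overline U$.

When a tree of spheres forms, the limit of $\nu_u$ may acquire an atom. Its mass is an integral combination of the $\chi$-weighted areas of the underlying simple spheres. For each choice of multiplicities, the limiting moments are therefore smooth functions on the usual stratum of simple configurations. For generic $\eta_i$, the equations \eqref{constraints} cut each such stratum transversally. So sphere bubbling still has codimension at least two.

The only boundary in codimension one is thus breaking at the cylindrical end. Since $\delta$ does not increase the level, $E_a$ is a cycle modulo $F_{\ell_a}$. The same argument applies to a path of data and proves independence.

For the last assertion we work modulo $F_{\ell_a}$, where the first $a$ equations already give compactness. We may then deform the last equation through
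\[
(1-\sigma)\big(p_{a+1}(u)-\eta_{a+1}(w)\big)+\sigma w_0^{a+1}=0,\qquad 0\leq\sigma\leq1,
\]
with a small generic perturbation. On the hyperplane $w_0=0$, take the remaining data to be the shift of data defining $E_a$. This hyperplane meets the $j$th cell transversally in the shifted $(j-1)$st cell, and $w_0^{a+1}$ has local degree $a+1$ along it. The count at $\sigma=1$ is therefore $(a+1)zE_a$.
\end{proof}

In the next statement we set $q=1$. The notation $O(z^K)$ stands for a Laurent series in $z^{-1}$ with no powers of $z$ above $z^K$.

\begin{lemma}\label{lem-pss}
There is an integer $K$, independent of $a$, such that every chain $e_a$ of degree $2n+2a$ representing $\xi_a$ satisfies
\[
\Psi(e_a)=a!\,z^as(z)+O(z^K).
\]
\end{lemma}

\begin{proof}
By \eqref{level}, the powers of $z$ that occur in $F_{\ell_a}$ in degree $2n+2a$ are bounded independently of $a$. Since $\Psi$ is polynomial and kills boundaries, we may assume that $e_a=E_a$.

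Glue the planes defining $E_a$ to the caps defining $\Psi$, and then multiply the Hamiltonian term by $\tau$, going from $1$ to $0$. The solutions are spheres with a cycle constraint at $\infty$. A solution of degree $d$ that contributes to the coefficient of $z^j$ satisfies $d+j\leq n+a$, by the index formula. Its energy is at most
\[
d+j/2+C\leq a+n+C-j/2,
\]
where $C$ is independent of $a$. This is less than $a$ once $j$ exceeds a constant $K$. For such $j$, Lemma \ref{lem-compact} applies throughout the deformation, and so the coefficient of $z^j$ does not change.

At $\tau=0$ we obtain a class $\sigma_a\in\mathsf H[z,q]/(q^a)$. It is the equivariant count of parametrized holomorphic spheres of degree less than $a$ that satisfy $u(0)=x$ and \eqref{constraints}, evaluated at $\infty$. For the constant sphere the equations read $\eta_i(w)=0$. Their Euler class is $a!\,z^a$, so
\[
\sigma_a=a!\,z^a\pt+O(q).
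\]

We now follow the standard proof of the quantum differential equation; see \cite{Giv}, and \cite{SW} for the monotone setting. Add a marked point constrained to a cycle dual to $c_1$ that avoids $x$. In $H^2_{S^1}(\PP^1)$ we have $[\infty]-[0]=z$. The three terms of this relation contribute as follows.
\begin{itemize}
\item A free marked point multiplies the count by the degree, and gives $q\partial_q\sigma_a$.
\item A marked point at $\infty$ gives $c_1\star\sigma_a$ by the splitting axiom. A component attached at $\infty$ has no effect on the moments.
\item A marked point at $0$ gives zero, since $u(0)=x$ and nothing bubbles there.
\end{itemize}
Hence $zq\partial_q\sigma_a=c_1\star\sigma_a$ modulo $q^a$. By uniqueness in \eqref{flat}, we get $\sigma_a=a!\,z^as$ modulo $q^a$. By homogeneity, the terms divisible by $q^a$ contain no power of $z$ above $z^n$.
\end{proof}

\section{Disjoint Lagrangians and isotropy}

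From now on $q=1$. Then $\mathsf C$ is a free $\C[z]$-module with one generator for each orbit.

\begin{proposition}\label{prop-cycle}
Let $L$ be admissible and let $H$ be constant near $L$. There is a cycle $e\in\mathsf C\otimes_{\C[z]}\mathbb F$ with $\Psi(e)=s(z)$ that involves only orbits satisfying
\[
\bA(\gamma)\leq H|_L+n+2.
\]
For the opposite direction of rotation, the same holds with $\Psi(e)=s(-z)$.
\end{proposition}

\begin{proof}
Start with $e_0=0$. By Lemma \ref{lem-classes}, we can choose successive representatives $e_a$ of $\xi_a$, changing each by a boundary, so that
\[
e_a=az\,e_{a-1}+r_a,\qquad r_a\in F_{\ell_{a-1}}.
\]
The chain $r_a$ has degree $2n+2a$. By \eqref{level}, each of its monomials satisfies
\[
\bA(\gamma)+j/2\leq H|_L+n+2.
\]
This bounds $j$ independently of $a$, and it restricts the orbits as required. Therefore the limit
\[
e=\lim_{a\to\infty}\frac{e_a}{a!\,z^a}=\sum_{a\geq1}\frac{r_a}{a!\,z^a}
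\]
exists in the $z^{-1}$-adic topology.

We have $\delta e_a\in F_{\ell_a}$, so the powers of $z$ in $\delta e_a$ are also bounded independently of $a$. Hence $\delta e=0$. Lemma \ref{lem-pss} gives $\Psi(e)=s(z)$.
\end{proof}

\begin{theorem}\label{thm-isotropic}
If $X$ contains two disjoint admissible Lagrangians $L_1$ and $L_2$, then $\cN$ is isotropic for every $Q$.
\end{theorem}

\begin{proof}
Take $H=0$ near $L_1$ and $H=n+5$ near $L_2$. Applying Proposition \ref{prop-cycle} to $L_1$ and $\mathsf C$ gives a cycle $e$ with $\Psi(e)=s(z)$. It is supported on orbits with $\bA\leq n+2$.

Applying it to $L_2$ and $\mathsf C^\vee$ gives a cycle $e'$ with $\Phi^\vee(e')=s(-z)$. It is supported on orbits with $n-\bA\leq-(n+5)+n+2$, that is, with $\bA\geq n+3$. The two supports are disjoint.

Let $\lambda,\lambda'\colon\mathbb F\to\C(z)$ be $\C(z)$-linear, and apply them to the coefficients of $e$ and $e'$. The maps $\delta$, $\Phi$ and $\Psi$ are polynomial in $z$, so they commute with $\lambda$ and $\lambda'$. Thus $\lambda(e)$ and $\lambda'(e')$ are cycles over $\C(z)$, still with disjoint supports. Since $\Phi\Psi$ is the identity on cohomology,
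\[
0=\langle\lambda'(e'),\lambda(e)\rangle
=\langle\lambda'(e'),\Phi\Psi\lambda(e)\rangle
=\big(\lambda'(s(-z)),\lambda(s(z))\big).
\]
As $\lambda$ varies, $\lambda(s(z))$ runs through $\cN$. As $\lambda'$ varies, $\lambda'(s(-z))$ runs through the vectors $v(-z)$ with $v\in\cN$.
\end{proof}

\section{The flat section of a point on a Fano manifold}

\subsection{A spectral criterion}

\begin{proposition}\label{prop-spectral}
If $\cN$ is isotropic, then $c_1\star$ has a multiple eigenvalue on the even cohomology whose modulus is at least the exponential type of $G$.
\end{proposition}

\begin{proof}
Substitute \eqref{frame} into \eqref{flat-z} and reduce modulo $\cN\otimes\mathbb F$. Since the $f_j$ are independent, we find that $\cN$ is preserved by the operator
\[
z^2\partial_z+c_1\star{}-z(n-\operatorname{gr}).
\]
So is $\cN\cap\mathsf H[z]$. Hence the span $\cN_0$ of the $v_j(0)$ is preserved by $c_1\star$. The vector $f=(f_j)$ satisfies $z^2f'=A(z)f$, where $A$ is polynomial and $-A(0)$ is the matrix of $c_1\star$ on $\cN_0$.

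Let $u$ be an eigenvalue of $c_1\star$ on $\cN_0$ of largest modulus. Gronwall's inequality along rays shows that $f=O(e^{(|u|+\varepsilon)/|z|})$ as $z\to0$, for every $\varepsilon>0$. So the type of $G$ is at most $|u|$.

If $\cN$ is isotropic, then so is $\cN_0$, and $u$ has an isotropic eigenvector. The operator $c_1\star$ is self-adjoint, so the pairing is nondegenerate on each generalized eigenspace. Therefore $u$ is not simple.
\end{proof}

\subsection{Two-point descendants}

Until Section \ref{sec-conclusion}, $X$ is Fano and $Q=1$. All degrees are anticanonical. Put
\[
V_{a,b}=\sum_\beta\langle\pt\psi^a,\pt\psi^b\rangle_{0,2,\beta}.
\]
Only classes of degree $a+b+n+1$ contribute.

\begin{lemma}\label{lem-rank}
If $\cN$ is isotropic, then the matrix $(V_{a,b})_{a,b\geq0}$ has finite rank.
\end{lemma}

\begin{proof}
We use the standard identity \cite{Giv}
\[
(z+w)\sum_{a,b}V_{a,b}\,z^{-a-1}w^{-b-1}=(s(z),s(w)).
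\]
By isotropy, each polynomial $(v_j(z),v_k(w))$ is divisible by $z+w$. By \eqref{frame}, the generating series of the $V_{a,b}$ is then a finite sum of products of a series in $z$ and a series in $w$.
\end{proof}

To estimate $V_{a,b}$ we use based quasimaps, as in \cite{Giv} and \cite{Bra}. We need the following facts from \cite[II.3, IV.3, V.2]{Kol}. A rational curve through a very general point is free, and so has degree at least two. Evaluation at a point is smooth on the space of free maps. Every Fano manifold contains a very free curve.

Fix a very general pair $(x,y)\in X\times X$. Embed $X$ by $|-mK_X|$ so that $x=[1:0:\cdots:0]$. Consider genus zero stable maps to $X\times\PP^1$ of bidegree $(d,1)$ that are graphs near $\infty$ and take the value $x$ there. Such a map has a parametrized component $f$ of some degree $d'$, and trees of degrees $e_i$ attached at points $t_i$. Givental's morphism sends it to the vector of polynomials
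\[
\prod_i(t-t_i)^{me_i}\cdot f(t),
\]
whose first entry is monic of degree $md$ and whose other entries have smaller degree.

The image $Z_d$ is a closed affine cone for the scaling of $t$, with weights between $1$ and $md$. Write $\PP Z_d$ for the associated substack of a weighted projective stack. Let $Z_d^\circ$ be the closure of the locus $d'=d$. Define $Z'_d$ and $Z_d^{\prime\circ}$ in the same way, using $y$.

The maps $f$ form a smooth variety of dimension $d'$. Each $t_i$ adds at most one parameter. It adds none if $e_i=1$, since the curves of degree one lie in a closed subset that avoids $x$. Thus
\begin{equation}\label{tails}
\text{a tree of degree $e_i$ contributes at most $e_i-1$ parameters.}
\end{equation}

Given a two-pointed stable map whose first marking maps to $x$, put that marking at $\infty$ and the direction of the second marking at $0$. This gives a morphism to $\PP Z_d$ under which $\mathcal O(1)$ pulls back to $\psi_1$. It is an isomorphism over the locus $d'=d$, where the stable maps are unobstructed. By \eqref{tails}, the rest of the image has smaller dimension. The string equation now gives
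\begin{equation}\label{period-degree}
g_d=\deg\PP Z_d^\circ=\deg\PP Z_d^{\prime\circ}.
\end{equation}
In particular $g_d\geq0$, and $g_d>0$ for infinitely many $d$.

Let $M_d$ be the closure of the locus of maps with irreducible domain in the fibre of $\bM_{0,2}(X,d)$ over $(x,y)$. If nonempty, it has dimension $d-n-1$. The classes $\psi_1$ and $\psi_2$ are nef on it.

\begin{lemma}\label{lem-enumerative}
Assume \eqref{excess}. Then $V_{a,b}=\int_{M_d}\psi_1^a\psi_2^b$, where $d=a+b+n+1$.
\end{lemma}

\begin{proof}
Map the whole fibre to $\PP Z_d\times\PP Z'_d$. Both $\psi$-classes are pulled back from this product. The irreducible locus is unobstructed, by generic smoothness. So it is enough to show that the reducible locus has image of dimension less than $d-n-1$.

Suppose that the markings lie on one component, of degree $d'<d$. This component moves in dimension $d'-n-1$, and the claim follows from \eqref{tails}.

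Suppose instead that they lie on different components $f_1$ and $f_2$. Let $e\geq0$ be the degree of the part of the curve between these components. Let $d_i$ be the degree of $f_i$ together with its other trees, so that $d_1+d_2+e=d$. The two nodes give a point of $R_e$, where $R_0$ is the diagonal.

Each $f_i$ is free or constant, so evaluation at its node is smooth when $x$ and $y$ are allowed to vary. For very general $(x,y)$, the condition on the nodes therefore has codimension at least $2n-\dim R_e$. This is at least $n-e$: for $1\leq e<n$ this is \eqref{excess}, and otherwise it is clear. Using \eqref{tails}, the image has dimension at most
\[
(d_1-1)+(d_2-1)-(n-e)=d-n-2.\qedhere
\]
\end{proof}

\subsection{Two degree estimates}

For a reduced closed substack $P$ of pure dimension in a product of two weighted projective stacks, let $\|P\|$ be the sum of its bidegrees. We use the following form of B\'ezout's inequality, which also holds with a single factor.

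\begin{lemma}\label{lem-bezout}
Consider the common zero locus in $P$ of some homogeneous polynomials of weight at most $w$, each depending on only one factor. Let $Y$ be a union of irreducible components of this locus, all of codimension $c$ in $P$. Then $\|Y\|\leq w^c\|P\|$.
\end{lemma}

\begin{proof}
We may assume that $P$ is irreducible, $Y$ is nonempty and $c\geq1$. One of the polynomials does not vanish on $P$. Its divisor has norm at most $w\|P\|$ and contains $Y$ in codimension $c-1$. Now use induction.
\end{proof}

Write $\widehat g_d=d!\,g_d$.

\begin{lemma}\label{lem-upper}
Assume \eqref{excess}. For each $j$ there is a constant $C_j$ such that
\[
0\leq V_{a,j}\leq C_j\,\frac{\widehat g_{a+j+n+1}}{(a+1)!}\qquad\text{for all }a.
\]
\end{lemma}

\begin{proof}
Put $k=a+j$ and $d=k+n+1$. Let $\Delta_{d_1,d_2}$ be the effective divisor on $M_d$ where a node separates the markings, with degrees $d_1,d_2\geq1$ on the two sides. Since the evaluation maps are constant, the divisor relations of \cite{LP} read
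\begin{equation}\label{divisors}
\psi_1+\psi_2=\sum\Delta_{d_1,d_2},\qquad d\,\psi_1=\sum d_2\,\Delta_{d_1,d_2}.
\end{equation}
Hence $d\psi_1-\psi_2$ is effective, and $\psi_1^{k-1}\psi_2\leq d\,\psi_1^k$ on each component of $M_d$.

The map from each component to $\PP Z_d$ is generically injective, so $\psi_1^k>0$. By the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz}, the sequence $\psi_1^{k-i}\psi_2^i$ is log-concave without internal zeros. It follows that $\psi_1^a\psi_2^j\leq d^j\psi_1^k$.

Choose $n$ general linear forms vanishing at $y$ and evaluate them on $f(0)$. This gives $n$ functions of weight $md$ on $Z_d^\circ$. The image of $M_d$ is a union of components of their zero locus, of codimension $n$. Lemma \ref{lem-bezout} and \eqref{period-degree} give $\int_{M_d}\psi_1^k\leq(md)^ng_d$. Therefore $V_{a,j}\leq m^nd^{n+j}\widehat g_d/d!$, which implies the claim.
\end{proof}

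\begin{lemma}\label{lem-lower}
Assume \eqref{excess}, and let $e$ be the degree of a very free curve. There is a constant $C$ such that, for all $d\geq1$,
\[
g_d^2\leq C\,d^{2e-n}\sum V_{a,b}.
\]
The sum is over $a+b=2(d+e)-n-1$ with $a,b\leq d+e$.
\end{lemma}

\begin{proof}
We may assume that $g_d>0$. Let $P\subset\PP Z_{d+e}\times\PP Z'_{d+e}$ be the closure of the set of pairs of maps of degree $d+e$ that take the same value at $0$. As above, $P$ has pure dimension $2(d+e)-n-2$.

Gluing such a pair at $0$ gives a union of two free curves. This is a smooth point of $\bM_{0,2}(X,2(d+e))$ on a boundary divisor. Since $(x,y)$ is very general, these curves form an open part of $\Delta_{d+e,d+e}$ in $M_{2(d+e)}$. By \eqref{divisors} and nefness, the $(a,b)$-bidegree of $P$ is at most $V_{a+1,b}+V_{a,b+1}$. It vanishes unless $a,b\leq d+e-1$. Hence $\|P\|\leq2\sum V_{a,b}$.

We claim that $P$ contains
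\[
Y=\PP(t^{me}Z_d^\circ)\times\PP(t^{me}Z_d^{\prime\circ}).
\]
The pairs of points joined by a very free curve of degree $e$ form a dense open subset of $X\times X$. Its projection to $X$ is open and contains $x$ and $y$. So it contains $f_1(0)$ and $f_2(0)$ when $f_1$ and $f_2$ are general members of components of $Z_d^\circ$ and $Z_d^{\prime\circ}$.

We can therefore join $f_1(0)$ and $f_2(0)$ to a common point $p$ by very free curves $h_1$ and $h_2$ of degree $e$. On each union $f_i\cup h_i$, the pullback of $T_X$ twisted down at $\infty$ and at $p$ has no $H^1$. So the union can be smoothed with both points fixed. The smoothed pairs lie in $P$, and they converge to $(t^{me}f_1,t^{me}f_2)$. This proves the claim.

Divisibility of both polynomial vectors by $t^{me}$ is the vanishing of coefficients of weight at most $m(d+e)$. By \eqref{tails}, the locus where it holds has dimension at most $2d-2=\dim Y$. So $Y$ is a union of components of this locus, of codimension $2e-n$ in $P$. Lemma \ref{lem-bezout} gives
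\[
g_d^2=\|Y\|\leq\big(m(d+e)\big)^{2e-n}\|P\|.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop-infinite}
If $X$ satisfies \eqref{excess}, then $(V_{a,b})$ has infinite rank. In particular, $\cN$ is not isotropic for $Q=1$.
\end{proposition}

\begin{proof}
Suppose that the rank is finite. Inverting a maximal nonsingular submatrix gives $j_0$ and constants $c_{ij}$ such that
\[
V_{a,b}=\sum_{i,j\leq j_0}V_{a,i}\,c_{ij}\,V_{b,j}\qquad\text{for all }a,b.
\]

For the pairs $(a,b)$ in Lemma \ref{lem-lower}, both indices lie between $d+e-n-1$ and $d+e$. Hence
\[
(a+1)!\,(b+1)!\geq c\,(d!)^2d^{2e-n+1}
\]
for a constant $c>0$. Put $l=e+j_0+n+1$. By Lemma \ref{lem-upper},
\[
V_{a,b}\leq\frac{C}{(d!)^2d^{2e-n+1}}\max_{1\leq j\leq l}\widehat g_{d+j}^{\,2}.
\]
Comparing with Lemma \ref{lem-lower}, we find $c'>0$ such that
\[
\max_{1\leq j\leq l}\widehat g_{d+j}\geq c'\sqrt d\;\widehat g_d
\]
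for all large $d$. Start from a large $d$ with $\widehat g_d>0$ and iterate. We obtain a subsequence with bounded gaps along which $\widehat g_d$ grows faster than any exponential. This contradicts $\widehat g_d\leq C^d$.

The last assertion follows from Lemma \ref{lem-rank}.
\end{proof}

\subsection{The intersection theorem}\label{sec-conclusion}

\begin{theorem}\label{thm-main}
Let $X$ be a Fano manifold as in (1), (2) or (3) of Theorem \ref{intro-main}. Then any two admissible Lagrangians in $X$ intersect.
\end{theorem}

\begin{proof}
By Theorem \ref{thm-isotropic}, it suffices to find one $Q$ for which $\cN$ is not isotropic.

(1) This is Proposition \ref{prop-infinite}, so we only need to check \eqref{excess} in the listed examples. On $G/P$ the space $\bM_{0,2}(X,e)$ has dimension $n+e-1$. Now let $n\leq4$.

If $e=n-1$, then $R_e\neq X\times X$. Indeed, two very general points would lie either on one component, of degree at least $n+1$, or on two free components, of total degree at least four.

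If $e=n-2$, a component of $R_e$ that dominates neither factor has dimension at most $2n-2=n+e$. One that dominates a factor comes from free curves of degree two, and has dimension at most $n+1$.

There remains $n=4$ and $e=1$. Curves of degree one do not cover $X$. So \eqref{excess} can fail only if $R_1$ contains a product $D_1\times D_2$ of prime divisors. Then through each point of $D_1$ there is an irreducible family of curves of degree one whose union contains $D_2$, and hence equals $D_2$. Thus $D_1=D_2$, which is the case we excluded.

(2) The quantum cohomology of a toric Fano manifold is generated by divisors, and it is semisimple for general $Q$ \cite{Iri}, \cite{OT}. Let $u_i(Q)$ be the eigenvalue of $c_1\star$ on the $i$th idempotent. Its derivative in the direction of a divisor class $D$ is the eigenvalue of $D\star$ on that idempotent. Since divisors generate, the functions $u_i$ have distinct differentials. So $c_1\star$ has simple spectrum for general $Q$, and Proposition \ref{prop-spectral} applies.

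(3) Take $Q=1$, and let $T$ be the spectral radius of $c_1\star$. Conjecture $\mathcal O$ says that $T$ is a simple eigenvalue, and that every eigenvalue of modulus $T$ is $T$ times a root of unity whose order divides the Fano index. The grading makes the spectrum, with multiplicities, invariant under these roots of unity. So all eigenvalues of modulus $T$ are simple. Gamma conjecture I then gives $G(t)\sim Ct^{-n/2}e^{Tt}$ as $t\to+\infty$, with $C\neq0$ \cite[Proposition 3.8]{GI}. So $G$ has type $T$, and Proposition \ref{prop-spectral} applies again.
\end{proof}

\end{document}
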